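\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Symplectic foliations on simply connected 5-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every almost contact structure on a closed simply connected 5-manifold is homotopic to one defined by a codimension one foliation with symplectic leaves. In particular, such a manifold has a Poisson structure of constant rank 4 exactly when $W_3=0$. We also construct such a foliation on $M\#(S^2\times S^3)$ for every closed oriented 5-manifold $M$ with $W_3(M)=0$, whatever its fundamental group.
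\end{abstract}

\section{Introduction}

In \cite{Mit}, Mitsumatsu equips Lawson's foliation \cite{La} of $S^5$ with a leafwise symplectic form. The foliation comes from an open book whose page is a symplectic 4-manifold with a periodic end. Here we take as pages the complements of tori in elliptic surfaces, and we use sums and surgeries along tori to reach every simply connected 5-manifold that is not excluded by homotopy theory.

By a {\em symplectic foliation} on an oriented 5-manifold $M$ we mean a smooth codimension one foliation with a smooth leafwise 2-form that is symplectic on each leaf. This is the same as a Poisson structure of constant rank 4. The tangent bundle of the leaves, with a compatible complex structure, is an almost contact structure. Recall that $M$ has an almost contact structure if and only if the integral Stiefel--Whitney class $W_3(M)$ vanishes.

We prove the following.

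\medskip
\noindent{\bf Theorem A.} {\em Let $M$ be a closed, simply connected, oriented $5$-manifold. Every almost contact structure on $M$ is homotopic to that of a symplectic foliation. In particular, $M$ has a symplectic foliation if and only if $W_3(M)=0$.}
\medskip

The classification of Smale \cite{Sm} and Barden \cite{Bar} turns this into a geography problem. For every group
$$H=\ZZ^k\oplus(\ZZ/m_1)^2\oplus\cdots\oplus(\ZZ/m_q)^2$$
and every integer $d\ge 0$, with $d=0$ if $k=0$, we must find a simply connected $M$ with $H_2(M)\cong H$ and a symplectic foliation whose first Chern class has divisibility $d$.

\medskip

It is an open problem which closed almost contact manifolds carry symplectic foliations. The neighboring problems are solved. Codimension one foliations were found on simply connected 5-manifolds by A'Campo \cite{AC} and in general by Thurston \cite{Th}. Contact structures were found on simply connected 5-manifolds by Geiges \cite{Ge} and in general in \cite{CPP,BEM}. There are also general existence theorems for symplectic foliations on open manifolds \cite{FF}, and for foliations whose leaves are only {\em conformally} symplectic \cite{BM,GT}.

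For symplectic foliations on closed 5-manifolds, the results we know of treat particular families. Besides \cite{Mit}, there are the constructions of Mori \cite{Mo} and Osorno Torres \cite{OT}. Closest to this article is the work of Kasuya, Kodama, Mitsumatsu and Mori \cite{KKMM}, who recover Mitsumatsu's theorem from a genus one Lefschetz fibration of $S^5$ over $S^3$.

\medskip

Our method shares some features with the one that Akhmedov, Baldridge, Baykur, Kirk and Park \cite{ABBKP} use for the geography of symplectic 4-manifolds. They chain a few models together along tori and choose the models by an arithmetic lemma. They then kill the remaining generators of the fundamental group outright, by surgery on tori with nullhomotopic meridians.

We work one dimension higher. We chain copies of the rational elliptic surface together along tori, choose a monodromy block by block, and kill the fundamental group of the mapping torus by one surgery on a 3-torus. Realizing 5-manifolds by products of Dehn twists is familiar from van Koert's work on contact open books \cite{vK}. The difference is that our pages are not exact, and the class of the symplectic torus must itself be killed. This is possible because the monodromy only has to preserve the symplectic form up to deformation.

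\medskip

The same gluing applies to arbitrary fundamental groups, at the cost of one stabilization.

\medskip
\noindent{\bf Theorem B.} {\em Let $M$ be a closed, connected, oriented $5$-manifold. Then $M\#(S^2\times S^3)$ has a symplectic foliation if and only if $W_3(M)=0$.}
\medskip

Here is an outline of the argument. Section \ref{surgery} foliates an open book whose page has a suitably fibered boundary, and shows how a second torus changes $c_1$. Sections \ref{homology} and \ref{twisting} compute $H_2$ of the open book when the monodromy is a product of twists. Section \ref{models} constructs two families of pages whose second homology has a basis of twisting classes, apart from one extra generator in the second family. In Section \ref{main} the first family gives $d=0$ and the second gives $d>0$. Theorem B is proved in Section \ref{general}.

\section{Torus surgery and open books}\label{surgery}

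Let $(V,\omega)$ be a compact symplectic 4-manifold with boundary. We call a diffeomorphism $\phi$ of $V$ {\em admissible} if it is the identity near $\partial V$, and $\omega$ is joined to $\phi^*\omega$ by a smooth path of symplectic forms $\omega_s$ that equal $\omega$ on a fixed neighborhood of $\partial V$. The class $[\omega_s]$ may vary. Admissible diffeomorphisms form a group. They extend by the identity to admissible diffeomorphisms of any symplectic 4-manifold containing $V$.

We call $V$ a {\em page} if $V$ and $Y=\partial V$ are connected, and $Y$ fibers over the circle in such a way that $\omega$ is nondegenerate on the fibers. Write
$$V_\phi=V\times[0,1]/(x,1)\sim(\phi(x),0),\qquad M(V,\phi)=V_\phi\cup_{Y\times S^1}(Y\times D^2).$$

The basic example of a page is the complement of a standard neighborhood of a symplectic torus $T$ of square zero in a closed symplectic manifold $X$. In that case $M(V,\phi)$ is obtained from the mapping torus $X_\phi$ by surgery on the 3-torus $T\times S^1$, regluing so that the circle factor bounds a disk.

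The next proposition is the turbulization used in \cite{Mit,Mo,OT}. We include a proof of the form we need.

\begin{prop}\label{foliate}
If $V$ is a page and $\phi$ is admissible, then $M(V,\phi)$ has a symplectic foliation whose restriction to $V_\phi$ has leaves $(V\times\{s\},\omega_s)$.
\end{prop}

\begin{proof}
Take the path $\omega_s$ to be constant near $s=0$ and $s=1$. It then defines a symplectic foliation on $V_\phi$.

Let $\eta=\omega|_Y$, and let $\alpha$ be the pullback of the angle form of the circle, so that $\alpha\wedge\eta$ is a volume form on $Y$. After changing the sign of $\alpha$ if necessary, the neighborhood theorem for hypersurfaces \cite{Got} gives a collar $[1,1+\epsilon)\times Y$ on which $\omega=\eta+dr\wedge\alpha$. We regard $r$ and $\theta=2\pi s$ as extending the polar coordinates of $D^2$.

Choose smooth functions $f,g,h\ge0$ of $r\in[0,1]$ with no common zero, such that $f$ and $h$ have disjoint supports, $(f,g,h)=(0,0,1)$ near $r=0$, and $(f,g,h)=(1,0,0)$ near $r=1$. On $Y\times D^2$ put
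\begin{align*}
\beta&=f\,d\theta+g\,dr+h\,\alpha,\\
\Omega&=\eta+f\,dr\wedge\alpha+g\,\alpha\wedge d\theta-rh\,dr\wedge d\theta.
\end{align*}
Both forms are smooth at $r=0$. Since $fh'=f'h=0$, we have $\beta\wedge d\beta=0$. Since $d\Omega=g'\,dr\wedge\alpha\wedge d\theta$, we have $\beta\wedge d\Omega=0$. Finally,
$$\beta\wedge\Omega^2=2(f^2+g^2+rh^2)\,\eta\wedge dr\wedge\alpha\wedge d\theta$$
vanishes nowhere, including at $r=0$, where $r\,dr\wedge d\theta$ is the area form of the disk. So $(\ker\beta,\Omega)$ is a symplectic foliation. Near $r=1$ it agrees with the one on $V_\phi$.
\end{proof}

\begin{lem}\label{lutz}
In Proposition \ref{foliate}, suppose that the interior of $V$ contains a symplectic torus $T$ of square zero near which $\phi=\id$ and $\omega_s=\omega$. Then for each $j\in\ZZ$ the foliation can be changed so that $c_1$ changes by $2j\PD[T\times S^1]$.
\end{lem}

\begin{proof}
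Choose a neighborhood $T\times D^2$ on which $\omega$ is a product. On $T\times D^2\times S^1$ the foliation is the product of $T$ with the foliation $\ker d\theta$ of $D^2\times S^1$.

Let $F:D^2\to\RR$ equal $1$ near the boundary and have $0$ as a regular value. The form $F\,d\theta+dF$ is integrable and nowhere zero, and equals $d\theta$ near the boundary. Use its kernel in place of $\ker d\theta$, with any leafwise area form extending the old one near the boundary, and take the product with $T$.

The normal direction $(\nabla F,F)$ defines a map $D^2/\partial D^2\to S^2$. By the Poincar\'e--Hopf theorem its degree is $\pm\chi(\{F\le0\})$. The Euler class of the plane field, and hence $c_1$, changes by twice this degree times the Thom class of $T\times S^1$. Every integer is the Euler characteristic of a compact subsurface of the open disk.
\end{proof}

\section{The homology of an open book}\label{homology}

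A diffeomorphism $\phi$ of $V$ that is the identity near $Y=\partial V$ has a {\em variation}
$$\var_\phi:H_2(V,Y)\to H_2(V),\qquad [x]\mapsto[\phi(x)-x].$$

\begin{lem}\label{coker}
If $V$ is simply connected and $Y$ is connected, then $M=M(V,\phi)$ is simply connected, and the inclusion of $V$ induces an isomorphism
$$H_2(V)/\im\var_\phi\cong H_2(M).$$
In particular $H^2(M)\to H^2(V)$ is injective.
\end{lem}

\begin{proof}
The group $\pi_1(V_\phi)$ is generated by the circle factor of $Y\times S^1$, and attaching $Y\times D^2$ kills this generator. Cutting $M$ open along one page gives $V\times[0,1]$, so $H_i(M,V)\cong H_{i-1}(V,Y)$. Under this identification the boundary map $H_3(M,V)\to H_2(V)$ is $\pm\var_\phi$. Also $H_2(M,V)\cong H_1(V,Y)=0$. The exact sequence of $(M,V)$ gives the isomorphism, and the last assertion follows by dualizing.
\end{proof}

Under the same hypotheses $H_2(V)$ is free, and the intersection pairing identifies $H_2(V,Y)$ with its dual $H_2(V)^*$.

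\section{Twisting classes and telescoping products}\label{twisting}

\begin{df}
A class $v\in H_2(V)$ with $v\cdot v=-2$ is a {\em twisting class} if there is an admissible diffeomorphism $\tau_v$, called a {\em twist}, whose variation is $x\mapsto(x\cdot v)v$. A {\em twisting line} is the subgroup generated by a twisting class. A {\em twisting plane} is a subgroup with a basis $B,R$ such that $B\cdot R=R\cdot R=0$, and $B$ and $B+R$ are twisting classes.
\end{df}

The class of a Lagrangian sphere is a twisting class, by means of its Dehn twist. If $v$ is a twisting class and $\psi$ is admissible, then $\pm\psi_*v$ are twisting classes, with twist $\psi\tau_v\psi^{-1}$. A twisting class remains one in any larger symplectic manifold, and in particular in a symplectic sum.

In a twisting plane,
$$(\tau_{B+iR})_*(B+jR)=-\bigl(B+(2i-j)R\bigr).$$
Hence every $B+jR$ with $j\in\ZZ$ is a twisting class, with a twist in the group generated by $\tau_B$ and $\tau_{B+R}$.

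To a sequence $v_1,\dots,v_r$ of twisting classes we attach the map $P:\ZZ^r\to H_2(V)$ with $P(e_i)=v_i$, its kernel $K$, and the unimodular bilinear form
$$\Theta(e_i,e_j)=\begin{cases}1& i=j,\\ -v_i\cdot v_j& i<j,\\ 0& i>j.\end{cases}$$
Let $C(v_1,\dots,v_r)$ be the cokernel of the map $K\to K^*$ defined by $\Theta$.

\begin{prop}\label{telescope}
Let $V$ be simply connected with connected boundary. Suppose that the twisting classes $v_1,\dots,v_r$ span a direct summand $\Lambda$ of $H_2(V)$, and let $\phi=\tau_{v_1}\cdots\tau_{v_r}$.
\begin{enumerate}
\item The image of $\var_\phi$ lies in $\Lambda$, and $\Lambda/\im\var_\phi\cong C(v_1,\dots,v_r)$.
\item Suppose the sequence is cut into consecutive blocks, and $\Lambda$ is the direct sum of the spans of the blocks. Then $C(v_1,\dots,v_r)$ is the direct sum of the groups $C$ of the blocks.
\end{enumerate}
\end{prop}

\begin{proof}
Applying the twists from right to left gives $\var_\phi(x)=\sum u_iv_i$, where
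$$u_i=x\cdot v_i+\sum_{j>i}(v_i\cdot v_j)u_j.$$
Regard $\Theta$ as an isomorphism $\ZZ^r\to(\ZZ^r)^*$. These equations say that $\var_\phi=P\,\Theta^{-1}P^*$. Since $\Lambda$ is a summand, the image of $P^*:H_2(V)^*\to(\ZZ^r)^*$ is the whole annihilator $K^\perp$ of $K$. Therefore
$$\Lambda/\im\var_\phi\cong\ZZ^r/(K+\Theta^{-1}K^\perp)\cong(\ZZ^r)^*/(\Theta K+K^\perp)\cong K^*/\Theta K.$$

In (2), $K$ is the direct sum of the kernels of the blocks. If $k$ belongs to the kernel of an earlier block than $k'$, then $\Theta(k',k)=0$ by definition, and $\Theta(k,k')=-P(k)\cdot P(k')=0$. So the sum is orthogonal.
\end{proof}

The spans of the blocks need not be orthogonal for the intersection form. This is what lets us chain blocks together without keeping track of how they meet.

\section{The model pages}\label{models}

Let $a,b$ be curves on $T^2$ that meet transversally once. Let $p:V_n\to D^2$ be the genus one Lefschetz fibration with $12n$ critical values whose vanishing cycles, for a distinguished system of arcs from a base point on $\partial D^2$, are
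$$a,b,a,b,\dots,a,b.$$
The monodromy around each consecutive group of twelve is $(t_at_b)^6=1$. Thus $V_n$ is the complement of a neighborhood of a regular fiber in the elliptic surface $E(n)$, and $E(n)$ is the sum of $n$ copies of $E(1)$ along tori. The manifold $V_n$ is simply connected. We write $T$ for the class of a fiber, and recall that $c_1(E(n))=(2-n)\PD(T)$; see \cite{GS}.

The construction of Thurston and Gompf \cite[Theorem 10.2.18]{GS} gives an almost complex structure $J$ for which $p$ is holomorphic, and a symplectic form $\omega$ taming $J$. We may assume that $(\omega,J)$ is K\"ahler in the Lefschetz charts, and that $\omega$ is a product on $T^2\times(\text{collar of }\partial D^2)$. With this form $V_n$ is a page.

\begin{lem}\label{fiberwise}
Let $\phi$ be a diffeomorphism of $V_n$ that is the identity near the boundary and covers a diffeomorphism $h$ of $D^2$. Then $\phi$ is admissible.
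\end{lem}

\begin{proof}
We first show that $d\phi$ is complex linear at each critical point (compare \cite[Proposition 1.3]{Go2}). In Lefschetz charts, $Q=z_1z_2$ satisfies $Q\circ d\phi=dh\circ Q$. So $d\phi$ preserves the pencil of quadratic forms spanned by $Q$ and $\bar Q$. After complexifying, the only degenerate members of this pencil are the multiples of $Q$ and of $\bar Q$, with kernels $T^{0,1}$ and $T^{1,0}$. Hence $d\phi$ is linear or antilinear. It is linear because $dh$ preserves orientation.

Elsewhere $\phi$ preserves the orientation of the fibers. So at every point the forms $\omega'_s=(1-s)\omega+s\phi^*\omega$ tame $J$ on $\ker dp$.

Choose a nonnegative 2-form $\nu$ on $D^2$ that vanishes near the boundary and is positive on the image of the support of $\phi$. Over that support, $\omega'_s(w,Jw)>0$ for unit vectors $w$ near $\ker dp$, and $p^*\nu(w,Jw)$ has a positive lower bound on the remaining unit vectors. Off the support, $\omega'_s=\omega$. Hence $\omega'_s+Np^*\nu$ tames $J$ for all $s$ once $N$ is large.

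For $0\le t\le N$, the form $\omega+tp^*\nu$ tames $J$, and the form
$$\phi^*\omega+tp^*\nu=\phi^*\bigl(\omega+t\,p^*(h^{-1})^*\nu\bigr)$$
tames $\phi^*J$. These three paths together join $\omega$ to $\phi^*\omega$.
\end{proof}

A {\em matching arc} is an embedded arc in $D^2$ that joins two critical values, avoids the others, and along which the two vanishing cycles are isotopic. The relation between such arcs and Dehn twists is standard \cite{AMP}. We need the fact that for torus fibers each arc carries two different twists.

\begin{lem}\label{matching}
Over a matching arc there are two spheres $S,S'$, each the union of the two thimbles and an annulus, such that $[S]-[S']=\pm T$ and both $[S]$ and $[S']$ are twisting classes.
\end{lem}

\begin{proof}
Let $D$ be a small disk around the arc. Up to isomorphism, the fibration over $D$ has two disjoint parallel curves $c,c'\subset T^2$ as vanishing cycles, and is a product outside thin annuli about them. These curves cut $T^2$ into two annuli. Adding either annulus to the two thimbles gives a sphere of square $-2$, and the two spheres differ by the fiber.

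Let $S$ be one of these spheres, and let $A\subset T^2$ be a slight enlargement of its annulus. The part $U$ of $p^{-1}(D)$ with fiber $A$ is a neighborhood of $S$, and the rest is $(T^2-A)\times D$. Let $h$ be the half twist of $D$ along the arc.

Both vanishing cycles are isotopic to the core of $A$, so the Hurwitz move induced by $h$ does not change them. Hence $h$ lifts to a diffeomorphism of $U$ that is the identity over a neighborhood of $\partial D$ and is $\id\times h$ near $\partial A\times D$. Extend the lift by $\id\times h$ over $(T^2-A)\times D$, and by the identity outside $p^{-1}(D)$. The result $\tau$ is admissible by Lemma \ref{fiberwise}.

If we forget the critical values, $h$ is isotopic to the identity relative to $\partial D$. So $\tau$ is isotopic, relative to $\partial V_n$, to a diffeomorphism supported in $U$. Its variation therefore has the form $x\mapsto\lambda(x\cdot S)[S]$. The map $\tau$ reverses the arc and preserves the orientation of the core of $A$, so $\tau_*[S]=-[S]$. This forces $\lambda=1$.
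\end{proof}

\begin{prop}\label{first}
\begin{enumerate}
\item $H_2(V_n)$ is the direct sum of $n$ twisting planes and $10n-1$ twisting lines.
\item $H_2(V_1)$ is the direct sum of one twisting plane, eight twisting lines, and the subgroup generated by the class of $a\times\partial D^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be the fiber over the base point. The thimbles $\Delta_1,\dots,\Delta_{12n}$ form a basis of $H_2(V_n,F)$, and there is an exact sequence
$$0\to\ZZ T\to H_2(V_n)\to H_2(V_n,F)\to H_1(F).$$
The kernel of the last map has basis $\Delta_l-\Delta_{l+2}$, for $1\le l\le12n-2$. The $l$th and $(l+2)$nd distinguished arcs together form a matching arc. So by Lemma \ref{matching} there is a twisting class $S_l$ mapping to $\Delta_l-\Delta_{l+2}$, and $\langle S_l,T\rangle$ is a twisting plane. The classes $T,S_1,\dots,S_{12n-2}$ form a basis of $H_2(V_n)$.

For $1\le i\le n$, let $\gamma_i$ be a circle enclosing the critical values numbered $12i-11,\dots,12i$. Choose it to cross each of their distinguished arcs once and to miss the other arcs. The fibration is trivial near $\gamma_i$. Let $R_i$ be the class of the torus $a\times\gamma_i$, which has square zero.

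We express $R_i$ in the basis. Deform $\gamma_i$ to the product of the twelve loops about the enclosed critical values. By the Picard--Lefschetz formula, carrying a curve $c$ around the $l$th loop contributes $\pm(c\cdot c_l)\Delta_l$, where $c_l$ is the vanishing cycle. The first loop has vanishing cycle $a$, so it contributes nothing and does not move $a$. The second has vanishing cycle $b$, so it contributes $\pm\Delta_{12i-10}$. It follows that $R_i$ is a combination of $T$ and $S_{12i-11},\dots,S_{12i-2}$ in which $S_{12i-10}$ has coefficient $\pm1$. Consequently, for any set of indices $i$, replacing $S_{12i-10}$ by $R_i$ leaves a basis.

For $n=1$, make this replacement and use the plane $\langle S_{10},T\rangle$. This proves (2).

For (1), make the replacement for $i=1,\dots,n-1$, and put $B_i=S_{12i-1}$. The arc under $B_i$ crosses $\gamma_i$ once, with vanishing cycle $a$. The Dehn twist of $D^2$ along $\gamma_i$ lifts, as a product with $\id_{T^2}$, to a diffeomorphism that is admissible by Lemma \ref{fiberwise}. It takes $B_i$ to $B_i\pm R_i$. This class has square $-2$, so $B_i\cdot R_i=0$, and $\langle B_i,R_i\rangle$ is a twisting plane. The last plane is $\langle S_{12n-2},T\rangle$. The remaining $10n-1$ basis elements are twisting classes.
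\end{proof}

The second model carries two tori, like the triples of \cite{ABBKP}. We will perform the surgery on the first and change $c_1$ along the second.

\begin{prop}\label{second}
For each $n\ge1$ there is a symplectic form on $X=E(n+1)$, a Lagrangian torus $T_1$, and a disjoint symplectic fiber $T_2$, with the following properties.
\begin{enumerate}
\item The class $[T_1]$ is nonzero in $H_2(X;\RR)$, and $X-T_1$ is simply connected.
\item $H_2(X-T_1)=\Lambda\oplus\ZZ\sigma$, where $\Lambda\cdot T_2=0$ and $\sigma\cdot T_2=1$.
\item $\Lambda$ is the direct sum of $n+1$ twisting planes and $10n+8$ twisting lines. The twists are admissible in the complement of a neighborhood of $T_1\cup T_2$.
\end{enumerate}
\end{prop}

\begin{proof}
Scale the forms on $V_n$ and $V_1$ so that their fibers have the same area. In each, parallel transport along the first distinguished arc gives a Lagrangian thimble. Near the boundary it is the product of a radial segment with a curve isotopic to $a$. Changing the product structure by an area preserving diffeomorphism of $T^2$, we may assume that this curve is a fixed linear circle $a$.

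Form the symplectic sum \cite{Go1}
$$X=V_n\cup(T^2\times\gamma\times[0,1])\cup V_1,$$
where $\gamma$ is a circle and the neck has a product form. Line up the two base points. The two thimbles and the annulus $a\times\{pt\}\times[0,1]$ then form a Lagrangian sphere $S$.

Let $a'$ be a circle parallel to $a$ and disjoint from it, and put $T_1=a'\times\gamma\times\{\frac12\}$. This torus is Lagrangian and misses $S$. Let $T_2$ be a fiber in the interior of the neck that misses $S$ and $T_1$.

Let $b$ be a linear circle meeting $a$ once. The annulus $b\times\{pt\}\times[0,1]$ meets $T_1$ once, and its boundary circles bound singular disks in $V_n$ and $V_1$. So $[T_1]\ne0$ and the meridian of $T_1$ is nullhomotopic in $X-T_1$. Since $X$ is simply connected, this proves (1).

The complement $N$ of an open tubular neighborhood of $T_1$ in the neck is the product of the torus $a\times\gamma$ with a pair of pants. Two boundary circles of the pair of pants are the copies of $b$ in $\partial V_n$ and $\partial V_1$. By the K\"unneth formula, the maps
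$$H_i(\partial V_n)\oplus H_i(\partial V_1)\to H_i(N),\qquad i=1,2,$$
are onto. For $i=2$ the kernel is generated by $(a\times\gamma,-a\times\gamma)$. For $i=1$ it has basis $(a,-a)$ and $(\gamma,-\gamma)$. The Mayer--Vietoris sequence therefore reads
$$0\to\frac{H_2(V_n)\oplus H_2(V_1)}{\langle(a\times\gamma,-a\times\gamma)\rangle}\to H_2(X-T_1)\to\ZZ^2\to0.$$

The sphere $S$ maps to $\pm(a,-a)$. A section of the neck that misses $T_1$ and $S$ caps off in $V_n$ and $V_1$ to a class $\sigma$ that maps to $\pm(\gamma,-\gamma)$. Orient it so that $\sigma\cdot T_2=1$.

Let $\Lambda$ be spanned by $[S]$ and the left hand group, so that (2) holds. By Proposition \ref{first}(2), the left hand group is the direct sum of $H_2(V_n)$, one twisting plane, and eight twisting lines. Proposition \ref{first}(1) and the Dehn twist along $S$ now give (3).
\end{proof}

\section{The main theorem}\label{main}

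We begin with the arithmetic that selects the blocks.

\begin{lem}\label{arith}
Let $V$ be simply connected with connected boundary. Let $\Lambda$ be a direct summand of $H_2(V)$ that is the direct sum of $q$ twisting planes and at least $k$ twisting lines. For any positive integers $m_1,\dots,m_q$, there is an element $\phi$ of the group generated by the corresponding twists such that $\im\var_\phi\subset\Lambda$ and
$$\Lambda/\im\var_\phi\cong\ZZ^k\oplus(\ZZ/m_1)^2\oplus\cdots\oplus(\ZZ/m_q)^2.$$
\end{lem}

\begin{proof}
By Proposition \ref{telescope} it suffices to choose one block for each line and each plane.

On $k$ of the lines use the block $(v,v)$. Its kernel is generated by $(1,-1)$, on which $\Theta$ takes the value $1+1-2=0$. So $C(v,v)=\ZZ$. On each other line use the block $(v)$, for which $C(v)=0$.

On a plane $\langle B,R\rangle$ use the block
$$\bigl(B,\ B+R,\ B+(m+1)R,\ B\bigr),$$
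which spans the plane. All intersection numbers are $-2$, so $\Theta$ has entries $1$ on the diagonal and $2$ above it. The kernel has basis
$$\kappa=(m,-m-1,1,0),\qquad\kappa'=(-1,0,0,1).$$
One computes $\Theta(\kappa,\kappa)=\Theta(\kappa',\kappa')=0$ and $\Theta(\kappa',\kappa)=-\Theta(\kappa,\kappa')=m$. Hence $C=(\ZZ/m)^2$.
\end{proof}

We use the following classification. The first part is due to Smale \cite{Sm} and Barden \cite{Bar}. The second follows from Barden's theorem on realizing automorphisms of $H_2$; see \cite{Ge,Ha}. The divisibility of the zero class is $0$.

\begin{thm}\label{classify}
Let $M$ be a closed, simply connected, oriented $5$-manifold with $W_3(M)=0$.
\begin{enumerate}
\item $H_2(M)\cong\ZZ^k\oplus(\ZZ/m_1)^2\oplus\cdots\oplus(\ZZ/m_q)^2$ for some $k$ and $m_i$. Among such manifolds, $M$ is determined up to diffeomorphism by $H_2(M)$ and by whether it is spin.
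\item If the first Chern classes of two almost contact structures on $M$ have the same divisibility, then an orientation preserving diffeomorphism takes one to a structure homotopic to the other.
\end{enumerate}
\end{thm}

\noindent{\em Proof of Theorem A.}
Let $\xi$ be an almost contact structure on $M$. Write $H_2(M)$ as in Theorem \ref{classify}, and let $d$ be the divisibility of $c_1(\xi)$. Since $c_1$ reduces to $w_2$, the manifold $M$ is spin exactly when $d$ is even.

It is enough to find a simply connected manifold with the same $H_2$ and a symplectic foliation for which $c_1$ has divisibility $d$. Indeed, that manifold is then diffeomorphic to $M$. Orientations can be matched by reversing the coorientation of the foliation, which does not change $c_1$, and Theorem \ref{classify}(2) applies. Below we set $m_i=1$ for any planes that are not needed.

\medskip

Suppose first that $d=0$. Choose $n\ge\max(k,q,1)$. By Proposition \ref{first} and Lemmas \ref{arith} and \ref{coker}, there is an admissible $\phi$ for which $M(V_n,\phi)$ is simply connected and has the required $H_2$. Proposition \ref{foliate} gives it a symplectic foliation.

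The Chern class of this foliation restricts on $V_n$ to $(2-n)\PD(T)$. This restriction is zero, because $T$ is represented by a fiber outside $V_n\subset E(n)$. So $c_1=0$ by Lemma \ref{coker}.

\medskip

Now suppose that $d>0$, so that $k\ge1$. Choose $n\ge\max(k,q)$ with $1-n\equiv d\pmod 2$, and take $(X,T_1,T_2)$ from Proposition \ref{second}. Lemma \ref{arith} gives a diffeomorphism $\phi$ of the complement of $T_1$ with
$$\Lambda/\im\var_\phi\cong\ZZ^{k-1}\oplus(\ZZ/m_1)^2\oplus\cdots\oplus(\ZZ/m_q)^2.$$
It is the identity near $T_1\cup T_2$, and there is a path of symplectic forms $\omega_s$ on $X$ from $\omega$ to $\phi^*\omega$ that is constant near $T_1\cup T_2$.

We make $T_1$ symplectic as in \cite{Go1}. Since $[T_1]\neq0$, some closed 2-form $\zeta$ on $X$ restricts to an area form on $T_1$. For small $\epsilon>0$, the forms
$$\omega_s+\epsilon\bigl((1-s)\zeta+s\,\phi^*\zeta\bigr)$$
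are symplectic and join $\omega+\epsilon\zeta$ to its pullback by $\phi$. They are independent of $s$ near $T_1\cup T_2$, and they make both tori symplectic. Let $V$ be the complement of a small standard neighborhood of $T_1$. Then $V$ is a page and $\phi$ is admissible.

By Proposition \ref{foliate}, $M'=M(V,\phi)$ has a symplectic foliation. By Lemma \ref{coker}, $M'$ is simply connected and
$$H_2(M')\cong(\Lambda/\im\var_\phi)\oplus\ZZ\sigma\cong H_2(M).$$

The class $u=\PD[T_2\times S^1]\in H^2(M')$ is primitive, since $u(\sigma)=\pm1$. Its restriction to $V$ is $\pm\PD[T_2]$, and $c_1(X)=(1-n)\PD[T_2]$. As restriction to $V$ is injective, the foliation has $c_1=\pm(1-n)u$. By Lemma \ref{lutz} and the choice of the parity of $n$, we can change it to a symplectic foliation with $c_1=du$. \qed

\medskip

\noindent{\bf Remark.} The proof is an algorithm, and the smallest page already gives many examples. On $V_1$, use the block
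$$\bigl(S_{10},\ S_{10}+T,\ S_{10}+(m+1)T,\ S_{10}\bigr)$$
followed by $S_1,\dots,S_9$. The product of these thirteen twists gives a symplectic foliation on the simply connected rational homology sphere with $H_2=(\ZZ/m)^2$. For $m=1$ this manifold is $S^5$, and we obtain another proof that $S^5$ has a symplectic foliation.

\section{Arbitrary fundamental group}\label{general}

For a general 5-manifold we start from a contact open book and turn its page into a page in the sense of Section \ref{surgery}. The price is a surgery on one circle, as in the construction of achiral Lefschetz fibrations on 4-manifolds by Etnyre and Fuller \cite{EF}. We use three published results.

\begin{enumerate}
\item A closed almost contact 5-manifold has a contact structure \cite{CPP,BEM}.
\item A closed connected contact 5-manifold is diffeomorphic to $M(W,\phi)$, where $W$ is a Weinstein domain with connected boundary and $\phi$ is a symplectomorphism equal to the identity near $\partial W$ (Giroux and Mohsen; see \cite{Gi}).
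\item Let $W$ be a symplectic 4-manifold with convex boundary $Y$, and choose an open book supporting the contact structure of $Y$. Attach 2-handles to $W$ along the binding, with the page framing. The new boundary fibers over the circle, and the symplectic form extends over the handles so that it is positive on the fibers (Eliashberg \cite[Theorem 1.1]{El}).
\end{enumerate}

The following lemma makes the surgery circle trivial.

\begin{lem}\label{double}
Every closed connected contact 3-manifold $Y$ has a supporting open book, with connected binding $L$ and page $\Sigma$, such that the inclusion $\Sigma\to Y$ is homotopic to a composite $\Sigma\to\Gamma\to Y$, where $\Gamma$ is a graph in which $L$ becomes nullhomotopic.
\end{lem}

\begin{proof}
Start with any supporting open book with connected binding \cite{Gi}. Draw its page $\Sigma_0$ as a half disk with bands attached along the round side. Let $\Sigma$ be the union of $\Sigma_0$ and its mirror image, glued along the straight side, and let $\rho:\Sigma\to\Sigma_0$ be the folding map. The boundary of $\Sigma$ is connected. It is folded onto an arc, so its image is nullhomotopic.

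Join the ends of the core of the $i$th band to their mirror images by two segments perpendicular to the straight side. With the two cores these form a simple closed curve $c_i$. It runs once over the $i$th mirror band and misses the other mirror bands. The curves $c_i$ normally generate the kernel of $\rho_*:\pi_1(\Sigma)\to\pi_1(\Sigma_0)$.

Attach the mirror bands one at a time, each time composing the monodromy with a right handed Dehn twist along $c_i$. Each step is a positive stabilization, so the final open book, with page $\Sigma$, supports the same contact structure. Each step plumbs a Hopf band with core $c_i$ onto the previous page in $Y$, so every $c_i$ is nullhomotopic in $Y$. Thus $\pi_1(\Sigma)\to\pi_1(Y)$ factors through $\rho_*$. Both $\Sigma$ and $\Sigma_0$ are homotopy equivalent to graphs, and we take $\Gamma$ to be a spine of $\Sigma_0$.
\end{proof}

\noindent{\em Proof of Theorem B.}
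The condition is necessary, because $W_3(M\#(S^2\times S^3))$ vanishes only if $W_3(M)$ does.

Conversely, if $W_3(M)=0$, write $M=M(W,\phi)$ using (1) and (2). Apply Lemma \ref{double} to $Y=\partial W$, and let $W^+$ be the result of attaching a 2-handle along $L$ as in (3). Then $W^+$ is a page. Extended by the identity, $\phi$ is a symplectomorphism of $W^+$, so it is admissible. By Proposition \ref{foliate}, $M(W^+,\phi)$ has a symplectic foliation.

Attaching the handle $D^2\times D^2$ to the page replaces the subset $(L\times D^2)\times D^2$ of $Y\times D^2$ by $D^2\times\partial(D^2\times D^2)$. So $M(W^+,\phi)$ is obtained from $M$ by surgery on the circle $L$. The framing consists of the normal to $L$ in $\Sigma$, together with a framing of the normal bundle of $\Sigma$ in $M$.

By Lemma \ref{double}, $L$ bounds a singular disk $D$ in $M$ such that the closed surface $\Sigma\cup D$ maps, up to homotopy, through a graph. Hence $w_2(M)$ vanishes on $\Sigma\cup D$. It follows that the framing determined by $\Sigma$ agrees, in $\pi_1(SO(4))=\ZZ/2$, with the one determined by $D$. In dimension five we may take $D$ to be embedded. Then $L$ is a standard circle in a ball with its standard framing, and the surgery yields $M\#(S^2\times S^3)$. \qed

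\medskip

In this last construction $c_1$ takes the value $\pm(2-2g)$ on the genus $g$ fiber of $\partial W^+$. That fiber is therefore homologically essential unless $g=1$, and the argument of Theorem A cannot be used to kill it. We do not know whether the summand $S^2\times S^3$ can always be omitted when $\pi_1(M)\ne1$. The corresponding problem for the spheres of dimension $7,9,\dots$ is also not addressed here.

\end{document}
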